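\documentclass[reqno,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\X}{{\rm X}}
\newcommand{\Y}{{\rm Y}}
\newcommand{\Z}{{\rm Z}}
\renewcommand{\O}{{\sf O}}
\renewcommand{\d}{{\mathrm d}}
\newcommand{\sfd}{{\sf d}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\Rb}{{\sf R}}
\newcommand{\rb}{{\sf r}}
\newcommand{\mad}{{\sf S}}
\newcommand{\pr}{{\sf Pr}}
\newcommand{\RCD}{{\sf RCD}}
\newcommand{\bd}{{\mathbf\Delta}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cD}{\mathcal D}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Ric}{\operatorname{Ric}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
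\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}

\title{From almost volume cone to almost metric cone:\\ the optimal exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that in an $\RCD(0,N)$ space, $N>2$, a ball with Bishop-Gromov deficit $\delta$ is, away from its boundary, $C\delta^\alpha$-close to a metric cone, where $\alpha=\min\{\frac1{N-1},\frac2{N+2}\}$ and a logarithmic factor is added if $N=4$. The exponent is optimal for every $N>3$.
\end{abstract}

\tableofcontents

\section{Introduction}

Much of the structure theory of manifolds with lower Ricci bounds rests on a theorem of Cheeger and Colding \cite{CC}: a ball for which the Bishop-Gromov inequality is almost an equality is Gromov-Hausdorff close to a ball centred at the tip of a metric cone.

The synthetic counterparts of manifolds with non-negative Ricci curvature are the $\RCD(0,N)$ spaces \cite{LV,St,AGS,Gi12}. For these, De Philippis and Gigli \cite{DPG} proved the rigid statement. Leaving aside the one-dimensional cases, if $\mm(B_\Rb(\O))=(\Rb/\rb)^N\mm(B_\rb(\O))$ for some $\rb<\Rb$, then $B_\Rb(\O)$ is locally isometric to a ball in the cone over an $\RCD(N-2,N-1)$ space, through a measure preserving map which is an isometry on $\bar B_{\Rb/2}(\O)$. Versions for annuli and exterior domains, based on the second order differentiation formula of \cite{GT}, are in \cite{Ch,GV}. Almost rigidity follows by compactness (see e.g.\ \cite{ABS}), but this gives no rate.

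On smooth $n$-manifolds a rate can be extracted from the proof in \cite{CC}. Huang, Luo and Zhou \cite{HLZ} recently did so, and bounded the distance from a cone by the power $\frac1{44(4n+1)}$ of the $L^1$ error of an almost conical function; see \cite{Xu} for the splitting theorem. For manifolds with Euclidean volume growth, \cite{Co12,CM} contain estimates of a different kind, in terms of the trace-free Hessian of a function built from the Green function and with constants depending on the volume growth. To our knowledge, the optimal dependence on the volume deficit was unknown even in the smooth case.

\bigskip

This paper determines the optimal exponent for all $N>3$. For $\delta\in(0,\frac12]$ put
\[
\omega_N(\delta):=\begin{cases}
\delta^{1/(N-1)}&\text{if }N>4,\\
\delta^{1/3}\log^{3/2}(1/\delta)&\text{if }N=4,\\
\delta^{2/(N+2)}&\text{if }2<N<4.
\end{cases}
\]
The cone over a metric space $\Z$ with $\diam\Z\le\pi$ is $\Y=[0,\infty)\times\Z$, with $\{0\}\times\Z$ collapsed to the tip $\O_\Y$ and $\sfd_\Y^2((\tau,z),(\tau',z'))=\tau^2+\tau'^2-2\tau\tau'\cos\sfd_\Z(z,z')$. A measure $\mm_\Z$ on $\Z$ induces $\mm_\Y:=\tau^{N-1}\d\tau\otimes\mm_\Z$.

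\begin{theorem}\label{thm:main}
Let $N>2$, $\theta\in(0,1)$, $\delta\in(0,\frac12]$, let $(\X,\sfd,\mm)$ be an $\RCD(0,N)$ space with full support, and let $\O\in\X$ and $\Rb>\rb>0$ satisfy
\begin{equation}\label{eq:hyp}
\mm(B_\rb(\O))\le(1+\delta)\Big(\frac\rb\Rb\Big)^N\mm(B_\Rb(\O)).
\end{equation}
Then there are a finite metric measure space $(\Z,\sfd_\Z,\mm_\Z)$ with $\diam\Z\le\pi$ and a Borel map $\pr:B_{\theta\Rb}(\O)\to\Z$ such that $\mad(x):=(\sfd(x,\O),\pr(x))\in\Y$ has the following properties, where $\eps=C(N,\theta,\rb/\Rb)\,\omega_N(\delta)$.
\begin{itemize}
\item[1)] $\sfd(x,y)\le\sfd_\Y(\mad(x),\mad(y))+\eps\Rb$ for all $x,y\in B_{\theta\Rb}(\O)$. If some geodesic from $x$ to $y$ lies in $B_{\theta\Rb}(\O)$, then also $\sfd_\Y(\mad(x),\mad(y))\le\sfd(x,y)+\eps\Rb$.
\item[2)] The image of $\mad$ is $\eps\Rb$-dense in $B_{\theta\Rb}(\O_\Y)$.
\item[3)] For every $1$-Lipschitz $f:\Y\to\R$ vanishing outside $B_{\theta\Rb}(\O_\Y)$,
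\[
\Big|\int_{B_{\theta\Rb}(\O)}f\circ\mad\,\d\mm-\int f\,\d\mm_\Y\Big|\le\eps\Rb\,\mm(B_\Rb(\O)).
\]
\end{itemize}
In particular, $B_{\theta\Rb/2}(\O)$ and $B_{\theta\Rb/2}(\O_\Y)$ are at pointed Gromov-Hausdorff distance at most $C\omega_N(\delta)\Rb$.
\end{theorem}

\begin{theorem}\label{thm:sharp}
Let $N>2$, $\theta,\rb\in(0,1)$ and $\Rb=1$. There is $c>0$ such that for every small $\delta$ there is an $\RCD(0,N)$ space satisfying \eqref{eq:hyp} in which $B_\theta(\O)$ is at pointed Gromov-Hausdorff distance at least $c\,\delta^{1/(N-1)}$ from $B_\theta(\O_\Y)$, for every cone $\Y$. If $N$ is an integer, $\X$ can be a smooth closed $N$-manifold with non-negative sectional curvature and ${\rm vol}(B_1(\O))\ge c$.

If $N>3$, there are also $\RCD(0,N)$ spaces satisfying \eqref{eq:hyp} for which this distance is at least $c\,\delta^{2/(N+2)}$.
\end{theorem}

Points (1)--(3) quantify the local isometry, its surjectivity and the preservation of the measure in \cite{DPG}. No non-collapsing is assumed. The rate is sharp for $N>4$ and for $3<N<4$, and sharp up to the logarithm for $N=4$. Two things are not settled here. For $2<N\le3$ we do not claim optimality: for $N=3$, for instance, we only locate the best exponent between $\frac25$ and $\frac12$. Also, $\Z$ is just a finite space, and we do not know whether an $\RCD(N-2,N-1)$ space can replace it at the same rate.

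We now describe the proof. As in \cite{CC}, we replace $\sfd^2(\cdot,\O)/2$ by a solution of $\Delta w=N$ and integrate $\Hess w-{\rm Id}$ along geodesics. The function $|\nabla w|^2-2w$ is subharmonic, an observation going back to Weinberger \cite{We} (compare \cite{Co12}), and this gives an $L^2$ bound on $\Hess w-{\rm Id}$ with no loss in the exponent. The difficulty is to pass from this integral bound to a statement about all pairs of points. Two ideas are used.

The first is to sweep. The gradient flow of $w$ drags a ball of radius $\rho$ along a tube, whose volume is at least of order $\rho^{N-1}$. Hence at scale $\delta^{1/(N-1)}$ most trajectories starting in any ball stay together; the argument is in the spirit of \cite{CDL,CN,KW,De}. The geodesics from a fixed point to such a tube fill a two-dimensional plate, which gains a second power of $\rho$. This gain degenerates for almost radial geodesics, but in that case the Hessian is small in the direction of the geodesic, and the two effects cancel.

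The second is to replace a geodesic by a broken line through random points. At distance $\ell$ from the endpoints, these points are chosen in balls of radius $\rho\ll\ell$. By the excess estimate of \cite{CN} this costs only $\rho^2/\ell$, rather than $\rho$. The balance between this cost and the error on the plate produces $\omega_N$, and the change of regime at $N=4$.

\section{Preliminaries}\label{se:prel}

Here $(\X,\sfd,\mm)$ is an $\RCD(0,N)$ space with full support and $N>2$. We take for granted the calculus of \cite{Gi12,Gi14} and write $\sfd_x:=\sfd(x,\cdot)$ and $\bd$ for the measure valued Laplacian. We use freely the Bishop-Gromov inequality, the relations $|\nabla\sfd_x|=1$ and $\bd\sfd_x^2\le2N\mm$, and the fact that a continuous function with $|\nabla f|\le1$ a.e.\ in an open set is $1$-Lipschitz along curves in that set. We put
\[
q:=\frac{N-1}{N-2}<\frac N{N-2}.
\]

\paragraph{Elliptic and parabolic estimates.} Let $B\subset B'$ be concentric balls of radii $s<s'$ and $u\in W^{1,2}(B')$. With $C=C(N,s'/s)$ we have
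\begin{align}
\operatorname*{ess\,sup}_Bu&\le C\fint_{B'}|u|\,\d\mm&&\text{if }\bd u\ge0,\label{eq:sub}\\
\Big(\fint_Bu^q\,\d\mm\Big)^{1/q}+s\fint_B|\nabla u|\,\d\mm+s^2\frac{|\bd u|(B)}{\mm(B)}&\le C\operatorname*{ess\,inf}_Bu&&\text{if }u\ge0,\ \bd u\le0.\label{eq:super}
\end{align}
Inequality \eqref{eq:sub} and the bound on the first term in \eqref{eq:super} are Moser's estimates, see \cite{BB,KM}. The second term is then bounded by Cauchy-Schwarz and the Caccioppoli inequality for $u^{-p}|\nabla u|^2$ with $p>1$ close to $1$, and the third by testing with a cut-off.

If $\Delta u=N$ in $B'$, then $|\nabla u|\le C(\|u\|_\infty/s+s)$ on $B$ \cite{Ji}, and the product of $u$ with a cut-off as in \cite{DPG} is a test function with bounded Laplacian. The improved Bochner inequality \cite{Ha} gives
\[
\bd\frac{|\nabla u|^2}2\ge\Big(|\Hess u|^2+\frac{(N-{\rm tr}\Hess u)^2}{N-n}\Big)\mm,
\]
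where $n\le N$ is the dimension of the tangent module; if $n=N$ the trace equals $N$ and the last term is absent. Expanding the squares,
\begin{equation}\label{eq:boch}
\bd\big(|\nabla u|^2-2u\big)\ge2|\Hess u-{\rm Id}|^2\,\mm.
\end{equation}
The heat flow ${\sf H}_t$ on measures satisfies \cite{EKS,JLZ}
\begin{equation}\label{eq:heat}
\int\sfd_x^2\,\d{\sf H}_{\rho^2}\delta_p\le\sfd^2(x,p)+2N\rho^2,\qquad{\sf H}_{\rho^2}\delta_p\ge c(N)\frac{\mm|_{B_\rho(p)}}{\mm(B_\rho(p))}.
\end{equation}

\paragraph{Geodesics.} For every $x$ and a.e.\ $y$ there is a unique geodesic $[x,y]$ from $x$ to $y$ \cite{GRS}. Integrals over it are taken with respect to arc length, and $\sigma:=\sfd_x/\sfd(x,y)\in[0,1]$ denotes the relative position on it. We need the following form of the segment inequality of \cite{CC}.

\begin{lemma}\label{le:seg}
Let $x\in\X$ and let $f,F\ge0$ be Borel functions with $\int_{[x,y]}f\le L$ for a.e.\ $y$. Then
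\[
\int f(y)\Big(\int_{[x,y]}\sigma^{N-1}F\Big)\d\mm(y)\le L\int F\,\d\mm.
\]
\end{lemma}
\begin{proof}
By \cite{CaM}, $\mm$ disintegrates along the geodesics issuing from $x$ into measures $j(s)\d s$, where $s=\sfd_x$ and $j(s)/s^{N-1}$ is non-increasing. On each of them
\[
\int f(l)\int_0^l(s/l)^{N-1}F(s)\,\d s\,j(l)\,\d l\le\int F(s)j(s)\,\d s\int f(l)\,\d l.\qedhere
\]
\end{proof}
Apply this with $f=1_{B_{6\eta}(x)}$ to the half $\sigma\ge\frac12$ of each geodesic, and exchange $x$ and $y$ for the other half. By doubling we get, for every $\eta>0$,
\begin{equation}\label{eq:seg}
\iint_{\sfd(x,y)\le6\eta}\frac1{\mm(B_\eta(x))}\Big(\int_{[x,y]}F\Big)\d\mm(x)\,\d\mm(y)\le C(N)\,\eta\int F\,\d\mm.
\end{equation}

\begin{lemma}\label{le:gt}
Let $g$ be a test function. For a.e.\ $(x,y)$, if $\gamma:[0,l]\to\X$ is the unit speed geodesic from $x$ to $y$, then $g\circ\gamma\in W^{2,1}(0,l)$ and for a.e.\ $s$
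\[
(g\circ\gamma)'(s)=\la\nabla g,\nabla\sfd_x\ra(\gamma_s),\qquad(g\circ\gamma)''(s)=\Hess g(\nabla\sfd_x,\nabla\sfd_x)(\gamma_s).
\]
Moreover $(g\circ\gamma)'(l)=\la\nabla g,\nabla\sfd_x\ra(y)$ and $(g\circ\gamma)'(0)=-\la\nabla g,\nabla\sfd_y\ra(x)$.
\end{lemma}
\begin{proof}
By \cite{GT}, if $\pi$ is an optimal geodesic test plan with bounded support and Kantorovich potentials $\phi_t$, then $t\mapsto g\circ{\rm e}_t$ is in $C^2([0,1],L^2(\pi))$, with derivatives $\la\nabla g,\nabla\phi_t\ra\circ{\rm e}_t$ and $\Hess g(\nabla\phi_t,\nabla\phi_t)\circ{\rm e}_t$. The portions $\sigma\ge1/k$ of the geodesics from $x$ to the points of a ball form such a plan. Letting $k\to\infty$ gives the claims on $(0,l]$. By \eqref{eq:seg}, $|\Hess g|$ is integrable on $[x,y]$ for a.e.\ $(x,y)$, and the last claim follows by symmetry.
\end{proof}

\paragraph{Flows.} Let $g$ be a compactly supported test function with bounded Laplacian. By \cite{AT}, $-\nabla g$ has a unique regular Lagrangian flow $x\mapsto x_t$, $t\in\R$. For given $t,u$ we have $(x_t)_u=x_{t+u}$ a.e., and the image of $\mm$ under $x\mapsto x_t$ has a density $J_t$ with $|\log J_t|\le|t|\|\Delta g\|_\infty$. For a.e.\ $x$ the speed of $x_t$ is $|\nabla g|(x_t)$. For a given Lipschitz $f$ and a.e.\ $(x,t)$ we have $\frac\d{\d t}f(x_t)=-\la\nabla f,\nabla g\ra(x_t)$.

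We record two consequences. First, $(J_u-1)/u$ is bounded, and testing with Lipschitz functions shows that it converges weakly$^*$ to $\Delta g$ as $u\to0$. Hence for $f\in L^1(\mm)$
\begin{equation}\label{eq:jac}
\frac\d{\d t}\int f(x_t)\,\d\mm(x)=\int f(x_t)\Delta g(x)\,\d\mm(x).
\end{equation}
Second (compare \cite{De}), for a.e.\ $(x,y)$ and a.e.\ $t$
\begin{equation}\label{eq:two}
\frac\d{\d t}\sfd(x_t,y_t)=-\int_{[x_t,y_t]}\Hess g(\nabla\sfd_{x_t},\nabla\sfd_{x_t}).
\end{equation}
Indeed, $(t,t')\mapsto\sfd(x_t,y_{t'})$ is Lipschitz, so by Rademacher's theorem and Lemma \ref{le:gt} the formula holds for $(x,y_u)$, for a.e.\ $(x,y,u)$. It then suffices to fix a typical $u$ and use the bounds on $J_u$.

\section{Proof of the main theorem}

From now on $C,c>0$ depend only on $N,\theta,\rb/\Rb$. In a hypothesis, `$\le c$' means that the quantity is small enough in terms of the constants already introduced. If $\delta\ge c$, Theorem \ref{thm:main} is trivial, with $\Z$ a point. After scaling we may thus work under the following assumption.

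\begin{assumption}
Condition \eqref{eq:hyp} holds with $\Rb=1$, $\mm(B_1(\O))=1$ and $\delta$ as small as needed.
\end{assumption}

We fix $h\in(0,\frac1{20}]$ with $\theta e^{20h}\le1$ and put
\[
\theta_j:=\theta e^{jh},\quad B_s:=B_s(\O),\quad\Omega:=B_{\theta_{12}},\quad\omega:=\omega_N(\delta),\quad\beta:=2\min\Big\{\frac1{N-1},\frac2{N+2}\Big\}.
\]
Since $N>2$, we have $\beta<1$ and $\delta/\omega^2\to0$ as $\delta\to0$.

\subsection{A replacement $w$ for the squared distance}

\begin{proposition}\label{prop:w}
There is a Lipschitz function $w$ on $B_{\theta_{17}}$ with $\Delta w=N$ such that, setting
\[
r:=\sqrt{2w},\qquad Q:=2w-|\nabla w|^2,\qquad H:=\Hess w-{\rm Id},
\]
we have $Q\ge\delta$ and $r^2\le\sfd_\O^2+C\delta$, and for $s\in[\sqrt\delta,\theta_{12}]$
\begin{gather}
s^2\fint_{B_s}|H|^2\,\d\mm+s\fint_{B_s}|\nabla Q|\,\d\mm+\Big(\fint_{B_s}Q^q\,\d\mm\Big)^{1/q}\le C\delta,\label{eq:west}\\
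\sup_{B_s}|r^2-\sfd_\O^2|\le Cs^2(\delta/s^2)^{\frac1{N+1}}.\label{eq:rough}
\end{gather}
In particular $|\nabla r|\le1$.
\end{proposition}
\begin{proof}
Let $b:=\sfd_\O^2/2$ and $\nu:=N\mm-\bd b\ge0$. Testing with $f:=(\min\{\sfd_\O^{-N},\rb^{-N}\}-1)^+$ we get
\[
\int f\,\d\nu=N\int f\,\d\mm-N\int_{B_1\setminus B_\rb}\sfd_\O^{-N}\,\d\mm=N\big(\rb^{-N}\mm(B_\rb)-1\big)\le N\delta,
\]
so that $\nu(U)\le C\delta$ for $U:=B_{\theta_{19}}$.

For $t\in[\rb,1]$ we have $\mm(B_t)\le(1+\delta)t^N$. Hence there is $p\in B_1$ at distance at least $c$ from $U$. Let $w_0$ solve $\Delta w_0=N$ in $U$ with $v:=b-w_0\in W^{1,2}_0(U)$. Then $-\bd v=\nu$, so $v\ge0$. The function $\psi:=(\theta_{19}^2/2-w_0)/N\in W^{1,2}_0(U)$ solves $\Delta\psi=-1$. Since $\bd\sfd_p^{-N}\ge c\,\mm$ on $U$, the maximum principle gives $0\le\psi\le C$. Therefore
\[
\int_Uv\,\d\mm=\int_U\la\nabla v,\nabla\psi\ra\,\d\mm\le C\nu(U)\le C\delta.
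\]
On $B_{\theta_{18}}$ we have $|\nabla w_0|\le C$, and $\int|\nabla v|\,\d\mm\le C\delta$ by \eqref{eq:super}. Thus
\[
P:=|\nabla w_0|^2-2w_0=2v-\la\nabla v,\nabla b+\nabla w_0\ra
\]
has $L^1$ norm at most $C\delta$ there. By \eqref{eq:boch} and \eqref{eq:sub}, $P\le C_0\delta$ on $B_{\theta_{17}}$.

Put $w:=w_0+\frac12(C_0+1)\delta$. Then $\delta\le Q\le2w\le\sfd_\O^2+C\delta$ and $\bd Q\le-2|H|^2\mm$. For $s\ge\sqrt\delta$ the essential infimum of $Q$ on $B_s$ is at most $C\delta$, so \eqref{eq:west} follows from \eqref{eq:super}.

Finally, $w(\O)\ge0$ means that $v(\O)\le C\delta$. By \eqref{eq:super}, the mean of $v$ on $B_{se^h}$ is at most $C\delta$, and on this ball $|\nabla v|\le\sfd_\O+r\le Cs$. If $v(x)=Ms^2$ at some $x\in B_s$, then $M\le C$ and $v\ge Ms^2/2$ on $B_{cMs}(x)$. By Bishop-Gromov, $M^{N+1}\le C\delta/s^2$, which gives \eqref{eq:rough}.
\end{proof}

We let $x_t$ be the flow of $-\nabla(\chi w)$, where $\chi$ is a cut-off equal to $1$ on $\Omega$ and supported in $B_{\theta_{13}}$. Then $|\log J_t|\le C|t|$, and while a trajectory is in $\Omega$
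\begin{equation}\label{eq:rad}
\frac\d{\d t}\log r(x_t)=-1+\frac Q{r^2}(x_t)\in[-1,0].
\end{equation}

\subsection{Gradient flow of $w$: good arcs and first metric information}

In this and the next two subsections we fix a \emph{scale} $s\in[\omega,\theta_3]$. We divide $\sfd$ by $s$, $w$ by $s^2$ and $\mm$ by $\mm(B_s)$, which does not change the flow. In these units let
\[
A_j:=\{x\in\Omega:|\log r(x)|<jh\},\qquad F:=|H|^2+|\nabla Q|,\qquad\delta_s:=\delta/s^2,\qquad\eta:=\Lambda\delta_s^{\frac1{N-1}}.
\]
The constant $\Lambda\ge1$ will be fixed in Proposition \ref{prop:good}. Both $\delta_s$ and $\eta$ are as small as we wish, uniformly in $s$. By Proposition \ref{prop:w}, $A_8$ is relatively compact in $\Omega$ and
\begin{equation}\label{eq:loc}
\int_{A_8}F\,\d\mm+\|Q\|_{L^q(A_8)}\le C\delta_s,\qquad\mm(B_\rho(p))\ge c\rho^N\quad\text{for }p\in A_8,\ \rho\le1.
\end{equation}

The \emph{arc} of $x\in A_7$ is the restriction of its trajectory to the component $I$ of $\{t:x_t\in A_7\}$ containing $0$. Curves obtained from it by a shift of time are also called arcs.

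\begin{definition}
An arc $(x_t)_{t\in I}$ is \emph{good} if:
\begin{itemize}
\item[(G1)] $r(x_t)$ is non-increasing and, for $t,t'\in I$,
\[
\Big|\log\frac{r(x_t)}{r(x_{t'})}+t-t'\Big|\le\eta,\qquad\sfd(x_t,x_{t'})\le|r(x_t)-r(x_{t'})|+\eta;
\]
\item[(G2)] for every $t\in I$, the points $y\in B_\eta(x_t)$ such that $\sfd(y_u,x_{t+u})>6\eta$ for some $u\in I-t$ form a set of measure at most $40^{-N}\mm(B_\eta(x_t))$.
\end{itemize}
We denote by $G\subset A_7$ the set of points whose arc is good.
\end{definition}
Goodness is invariant under shifts of time. It can be tested at rational times, so $G$ is Borel. By (G1), $|I|\le1$, the arc crosses the whole of $A_7$, and $t\in I$ whenever $0\in I$ and $|\log r(x_0)-t|<7h-\eta$.

\begin{proposition}\label{prop:good}
For a suitable $\Lambda$ we have $\mm(A_7\setminus G)\le C\delta_s$ and
\begin{equation}\label{eq:dens}
\mm(B_\rho(p)\cap G)\ge\tfrac12\mm(B_\rho(p))\qquad\forall p\in A_6,\ \rho\in[\eta/20,c].
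\end{equation}
\end{proposition}
\begin{proof}
In this proof the constants do not depend on $\Lambda$. On $A_7$ we have $r^2\ge\frac13$. The speed of a trajectory exceeds $|\frac\d{\d t}r(x_t)|$ by $|\nabla w|(1-|\nabla w|/r)\le Q/r$. Together with \eqref{eq:rad}, this shows that (G1) holds for a.e.\ $x$ such that $\int_{-2}^2(1_{A_7}Q)(x_t)\,\d t\le\eta/3$. By Chebyshev's inequality, the other points have measure at most $C(\delta_s/\eta)^q\le C\delta_s$.

For $x$ satisfying (G1), let $n(x):=\sup_{t\in I}\mm(B_\eta(x_t))$. Let $L(x)$ be the set of $y$ such that $\sfd(x_t,y_t)<\eta$ and $\sfd(x_{t'},y_{t'})>6\eta$ for some $t,t'\in I$. By \eqref{eq:two},
\[
\Big|\frac\d{\d t}\sfd(x_t,y_t)+\sfd(x_t,y_t)\Big|\le\int_{[x_t,y_t]}|H|.
\]
Integrate this up to the first time at which the distance is $6\eta$. As $|I|\le1$, Cauchy-Schwarz gives, for a.e.\ $x$ and a.e.\ $y\in L(x)$,
\[
\int_I1_{\{\sfd(x_t,y_t)\le6\eta\}}\Big(\int_{[x_t,y_t]}|H|^2\Big)\d t\ge\eta/6.
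\]
By the bounds on $J_t$, \eqref{eq:seg} and \eqref{eq:loc} we deduce that $\int\mm(L(x))/n(x)\,\d\mm(x)\le C\delta_s$. So, for a small $c_0$, we have $\mm(L(x))\le c_0n(x)$ outside a set of measure $C\delta_s/c_0$.

For such $x$, the exceptional set in (G2) has measure at most $Cc_0n(x)$ for every $t$. Choose $t^*$ with $\mm(B_\eta(x_{t^*}))\ge n(x)/2$. The non-exceptional points of this ball flow into $B_{7\eta}(x_t)$, so by doubling $\mm(B_\eta(x_t))\ge c\,n(x)$ for every $t\in I$, with $c$ independent of $c_0$. Thus (G2) holds if $c_0$ is small, and the first claim is proved.

Let $E:=A_7\setminus G$ and $B:=B_\rho(p)$. For $t\in[0,h/2]$, almost every point of $B\cap E$ is of the form $x_t$ with $x\in E$. Along trajectories in $\Omega$ the function $w$ decreases at rate $|\nabla w|^2$, hence
\[
\int_{B\cap E}|\nabla w|^2\,\d\mm\le C\int_E\int_0^{h/2}(1_B|\nabla w|^2)(x_t)\,\d t\,\d\mm(x)\le C\,\mm(E)\operatorname*{osc}_Bw\le C\delta_s\rho.
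\]
Moreover $|\nabla w|^2\ge\frac16$ on $B\setminus\{Q\ge\frac16\}$, and $\mm(B\cap\{Q\ge\frac16\})\le C\delta_s^q\le C\delta_s\eta$. Therefore $\mm(B\cap E)\le C\delta_s\rho\le C\Lambda^{1-N}\rho^N$, and \eqref{eq:dens} follows for $\Lambda$ large.
\end{proof}

\begin{lemma}\label{le:lip}
Let $(x_t)$ be a good arc.
\begin{itemize}
\item[i)] If $(y_t)$ is an arc which is good at one of the scales $s,se^{\pm h}$ and $\sfd(x_0,y_0)\le\eta/4$, then $\sfd(x_t,y_t)\le18\eta$ whenever both points are defined.
\item[ii)] If $(y_t)$ is good at scale $s$, $x_t,x_{t'}\in A_5$ and $\sfd(x_t,y_t)\le c$, then
\[
\sfd(x_{t'},y_{t'})\le C(\sfd(x_t,y_t)+\eta).
\]
\end{itemize}
\end{lemma}
\begin{proof}
In the present units, the radius $\eta'$ appearing in (G2) for $(y_t)$ lies in $[\eta/2,2\eta]$. So $B_{\eta/4}(x_0)$ is contained in both $B_\eta(x_0)$ and $B_{\eta'}(y_0)$, and has at least $12^{-N}$ times the measure of each. It thus contains a point which is exceptional for neither arc, and (i) follows.

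For (ii), take points spaced by at most $\eta/20$ along a geodesic from $x_t$ to $y_t$. By \eqref{eq:dens} we can move the intermediate ones into $G$ by less than $\eta/20$. Their arcs are defined at time $t'-t$, and we apply (i) to consecutive ones.
\end{proof}

\subsection{Gradient flow of $w$: effect on typical pairs}

For $x,y\in A_7$ with $\sfd(x,y)\le c$ and $\lambda,\lambda'>0$ we define
\begin{align}
a(x,y)&:=\frac{\sfd^2(x,y)-(r(x)-r(y))^2}{r(x)r(y)},\notag\\
\cD^2(x,y;\lambda,\lambda')&:=(\lambda r(x)-\lambda'r(y))^2+\lambda\lambda'r(x)r(y)a(x,y)\label{eq:D}\\
&\phantom:=\lambda\lambda'\sfd^2(x,y)+(\lambda'-\lambda)\big(\lambda'r^2(y)-\lambda r^2(x)\big).\notag
\end{align}
In a cone, $a$ depends only on the angle between $x$ and $y$, and $\cD$ is the distance between the dilated points $\lambda x$ and $\lambda'y$. The function $\kappa_x:=1-\la\nabla r,\nabla\sfd_x\ra^2\in[0,1]$ measures how far geodesics from $x$ are from being radial.

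\begin{lemma}\label{le:der}
For a.e.\ $(x,y)$ and a.e.\ $t$ such that $x,y_t\in A_6$ and $\sfd(x,y_t)\le c$ we have $|\frac\d{\d t}a(x,y_t)|\le C\sfd(x,y_t)\mathcal E(x,y_t)$, where
\[
\mathcal E(x,y):=Q(y)+\kappa_x(y)\int_{[x,y]}\sigma|H|+\int_{[x,y]}F.
\]
\end{lemma}
\begin{proof}
Write $y$ for $y_t$, let $\gamma:[0,l]\to\X$ parametrize $[x,y]$, and put $\varphi:=w\circ\gamma$ and $k:=\varphi''-1$. We have $a=2-2\Pi/(r(x)r(y))$ with $\Pi:=w(x)+w(y)-\sfd^2(x,y)/2$. By Lemma \ref{le:gt}, the time derivative of $\Pi$ is $Q(y)-r^2(y)+l\varphi'(l)$. Using \eqref{eq:rad} and
\[
\int_0^luk(u)\,\d u=l\varphi'(l)-w(y)+w(x)-l^2/2,
\]
we obtain
\[
\frac{\d a}{\d t}=-\frac2{r(x)r(y)}\Big(\int_0^luk(u)\,\d u+Q(y)\Big(1-\frac\Pi{r^2(y)}\Big)\Big).
\]
Here $|1-\Pi/r^2(y)|\le Cl$, so it remains to bound the integral.

Let $e:=\nabla\sfd_x$, $\lambda:=\la\nabla w,e\ra/r^2$ and $V:=e-\lambda\nabla w$. Since $|\nabla w|\le r$ we have $|V|^2\le\kappa_x$. Since $2H(\nabla w,\cdot)=-\d Q$,
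\[
|H(e,e)|=|H(V,V)+\lambda H(\nabla w,e+V)|\le\kappa_x|H|+|\nabla Q|/r.
\]
By Lemma \ref{le:gt}, $k=H(e,e)$ along $\gamma$. Moreover $r^2\kappa_x=2\varphi-\varphi'^2$ along $\gamma$, and the derivative of this function is $-2\varphi'k$. Hence $\kappa_x\le C\kappa_x(y)+C\int_{[x,y]}|H|$ a.e.\ on $[x,y]$. We conclude using $(\int_{[x,y]}|H|)^2\le l\int_{[x,y]}|H|^2$.
\end{proof}

For $\ell\ge\eta$ write $\ell=\eta\xi^{N+2}$ with $\xi\ge1$, and put
\[
\rho(\ell):=\eta\xi^3,\qquad e(\ell):=\begin{cases}\eta\xi^{(4-N)/2}&\text{if }N>4,\\ \eta(1+\log\xi)^{1/2}&\text{if }N=4,\\ \eta\xi^{4-N}&\text{if }N<4.\end{cases}
\]
Observe that $\rho(\ell)^2/\ell=\eta\xi^{4-N}\le e(\ell)$. Summing a geometric series, or $O(\log(1/\eta))$ terms if $N=4$, we see that for any $\ell_0\ge\eta$
\begin{equation}\label{eq:sum}
\eta+\sum_{j\ge0:\ 2^j\ell_0\le1}e(2^j\ell_0)\le C\eps_s,\qquad\text{where }\eps_s:=\omega s^{-\beta}.
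\end{equation}
Notice that $\eps_s\le\omega^{1-\beta}$ is small. The next proposition is the main estimate of the paper.

\begin{proposition}\label{prop:pair}
There is a constant $M$ with the following property. Let $\ell:=\sfd(p,p')\in[M\eta,c]$ and $\rho:=\rho(\ell)$. Let $\mu,\mu'$ be the normalized restrictions of $\mm$ to the intersections of $G$ with two balls centred at $p,p'$ with radii in $[\rho/2,2\rho]$. If $p\in A_4$, $|\log r(p)-t|<4h$ and $|t-t'|\le c\ell$, then
\[
\iint\big|\sfd(x_t,y_{t'})-\cD(x,y;e^{-t},e^{-t'})\big|\,\d\mu(x)\,\d\mu'(y)\le Ce(\ell).
\]
\end{proposition}
\begin{proof}
Divide the interval between $0$ and $t$ into the least possible number of equal parts of length at most $c\ell$, with endpoints $u_0=0,\dots,u_n=t$. In the plane of times, let $\Gamma$ be the staircase with corners
\[
(u_0,u_0),\ (u_0,u_1),\ (u_1,u_1),\ \dots,\ (u_n,u_n),\ (t,t').
\]
Its length is at most $C$. If $M$ is large, then $\rho/\ell$ is small, and Lemma \ref{le:lip} and (G1) give
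\begin{equation}\label{eq:comp}
c\ell\le\sfd(x_u,y_{u'})\le C\ell\qquad\forall(u,u')\in\Gamma.
\end{equation}
Thus the geodesics $[x_u,y_{u'}]$ corresponding to one side of $\Gamma$ lie in a shell $\Sigma=\{|r-e^{-u_k}r(p)|\le C\ell\}\subset A_6$. The shells of the various sides have bounded overlap.

Let $\E$ denote integration with respect to $\mu\otimes\mu'$ and to arc length on $\Gamma$. The integrands are evaluated at $(x_u,y_{u'})$ on the sides where $y$ moves, and at $(y_{u'},x_u)$ on the others. The two cases are symmetric and we only discuss the first. Compare \eqref{eq:D} with the identity $\sfd^2(x,y)=(r(x)-r(y))^2+r(x)r(y)a(x,y)$ written for $(x_t,y_{t'})$. By \eqref{eq:comp}, Lemma \ref{le:der} and \eqref{eq:rad}, the integral in the statement is at most $C\,\E[\mathcal E]$. We claim that
\begin{equation}\label{eq:three}
\E[Q]\le C\delta_s\rho^{2-N},\qquad\E\Big[\int F\Big]\le C\delta_s\ell\rho^{1-N},\qquad\E\Big[\kappa\int\sigma^{N-1}F\Big]\le C\delta_s\rho^{2-N}.
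\end{equation}

Let $\mu'_u$ be the law of $y_u$. By \eqref{eq:loc} and \eqref{eq:dens} its density is at most $C\rho^{-N}$. By Lemma \ref{le:lip} and (G1) it is concentrated on a set of diameter at most $C\rho$, on which $|r-e^{-u}r(p')|\le C\rho$. So for any interval $J$ of times occurring in $\Gamma$,
\begin{equation}\label{eq:sweep}
\mu'_J:=\int_J\mu'_u\,\d u\le C\rho^{1-N}\mm.
\end{equation}
By H\"older's inequality $\int Q\,\d\mu'_J\le C\delta_s\rho^{(1-N)/q}=C\delta_s\rho^{2-N}$, which is the first bound.

For the second, fix $(u,u')$ and $x$. The density of $\mu'_{u'}$ has integral at most $C\rho^{1-N}$ along any geodesic. By Lemma \ref{le:seg}, the halves of the geodesics near $y_{u'}$ contribute at most $C\rho^{1-N}\int_\Sigma F\,\d\mm$. The same holds for the other halves, exchanging $x$ and $y$. We then integrate over each side, which has length at most $C\ell$, and sum using the bounded overlap.

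For the third, consider a side on which $z:=x_u$ is fixed and $u'$ ranges in $J$. The measure $\mu'_J$ is concentrated on the closure $\mathcal T$ of the union of the corresponding pieces of good arcs. By Lemma \ref{le:lip} and (G1),
\[
\sfd(z_1,z_2)\le|r(z_1)-r(z_2)|+C\rho\qquad\forall z_1,z_2\in\mathcal T.
\]
Let $\gamma$ be a typical unit speed geodesic from $z$ meeting $\mathcal T$, and let $z_1,z_2$ be its first and last points in $\mathcal T$. Between them $\kappa_z=1-(r\circ\gamma)'^2\le2(1-|(r\circ\gamma)'|)$, so
\[
\int_\gamma\kappa_z1_{\mathcal T}\le2\big(\sfd(z_1,z_2)-|r(z_1)-r(z_2)|\big)\le C\rho.
\]
By \eqref{eq:sweep} and Lemma \ref{le:seg} with $f=\kappa_z1_{\mathcal T}$, this side contributes at most $C\rho^{2-N}\int_\Sigma F\,\d\mm$. Summing over the sides completes the proof of \eqref{eq:three}.

Now split each geodesic at $\sigma=1/\xi$ and let $\mathcal I:=\int_{1/\xi}^1\sigma^{3-N}\d\sigma$. Since $\kappa\le1$, Cauchy-Schwarz gives
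\[
\kappa\int\sigma|H|\le C\Big(\ell\,\mathcal I\,\kappa\int\sigma^{N-1}F\Big)^{1/2}+C\Big(\ell\,\xi^{-3}\int F\Big)^{1/2}.
\]
Using \eqref{eq:three}, $\delta_s\le\eta^{N-1}$, $\ell=\eta\xi^{N+2}$ and $\rho=\eta\xi^3$, we find
\[
\E[\mathcal E]\le C\eta\big(\xi^{6-3N}+\xi^{4-N}\mathcal I^{1/2}+\xi^{(4-N)/2}+\xi^{5-2N}\big).
\]
Finally, $\mathcal I$ is bounded by $C\xi^{N-4}$ if $N>4$, by $\log\xi$ if $N=4$ and by $C$ if $N<4$. In each case the right hand side is at most $Ce(\ell)$.
\end{proof}

\subsection{From typical pairs to all good arcs}

\begin{proposition}\label{prop:chain}
Let $(x_t),(y_t)$ be good arcs with $x_0,x_t\in A_3$ and $d:=\sfd(x_0,y_0)\le c$, and let $|t-t'|\le cd$. Then
\[
|a(x_t,y_{t'})-a(x_0,y_0)|\le C\eps_s(d+\eps_s).
\]
\end{proposition}
\begin{proof}
If $d\le C\eta$, both terms are at most $C\eta^2$ by Lemma \ref{le:lip}. So we can assume that $d/\eta$ is large. Then $\sfd(x_t,y_{t'})$ is comparable to $d$. Put $\lambda:=e^{-t}$, $\lambda':=e^{-t'}$ and $\cD:=\cD(x_0,y_0;\lambda,\lambda')$, which is also comparable to $d$. It is enough to prove that
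\begin{equation}\label{eq:upper}
\sfd(x_t,y_{t'})\le\cD+C\eps_s.
\end{equation}
Indeed, squaring and using (G1) we then get $a(x_t,y_{t'})\le a(x_0,y_0)+C\eps_s(d+\eps_s)$. The opposite bound follows by moving the origins of time to $x_t$ and $y_{t'}$ and flowing back.

Let $\gamma:[0,d]\to\X$ be a unit speed geodesic from $x_0$ to $y_0$. Let $\tau_1<\dots<\tau_n$ be the numbers $2^{-j}d$ and $(1-2^{-j})d$, for all $j\ge1$ with $2^{-j}d\ge M\eta$. Put $\tau_0:=0$, $\tau_{n+1}:=d$, $\ell_i:=\tau_{i+1}-\tau_i$ and $\rho_i:=\rho(\ell_i)$. Each value of $\ell_i$ occurs at most four times, and $\ell_0,\ell_n\le2M\eta$.

Let $z^0:=x_0$ and $z^{n+1}:=y_0$. For $1\le i\le n$ choose $z^i$ independently and uniformly in $G\cap B_{\rho_i}(\gamma_{\tau_i})$, and put $d_i:=\sfd(z^i,z^{i+1})$. For $1\le i<n$ consider the excess
\[
{\rm ex}_i:=\sfd(x_0,z^i)+d_i+\sfd(z^{i+1},y_0)-d\ge0.
\]
Suppose for a moment that $z^i,z^{i+1}$ had the laws ${\sf H}_{\rho_i^2}\delta_{\gamma_{\tau_i}}$ and ${\sf H}_{\rho_{i+1}^2}\delta_{\gamma_{\tau_{i+1}}}$. Since $\ell_i\le\min\{\tau_i,d-\tau_{i+1}\}$, the first bound in \eqref{eq:heat} would give that the mean of ${\rm ex}_i$ is at most $C\rho_i^2/\ell_i$. As ${\rm ex}_i\ge0$, the second bound in \eqref{eq:heat} and \eqref{eq:dens} give the same estimate for the actual laws. Also, by the triangle inequality, $\sum_{i=0}^nd_i-d\le\sum_{i=1}^{n-1}{\rm ex}_i$.

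Define $\lambda_i=e^{-t_i}$ and weights $b_i$ by
\[
\frac1{\lambda_i}=\frac{1-\tau_i/d}\lambda+\frac{\tau_i/d}{\lambda'},\qquad b_i:=\frac{\lambda_i\lambda_{i+1}\ell_i}{\lambda\lambda'd}.
\]
Then $\lambda_{i+1}-\lambda_i=b_i(\lambda'-\lambda)$, $\sum_{i=0}^nb_i=1$ and $|t_{i+1}-t_i|\le C|t-t'|\ell_i/d$. Let $\cD_i:=\cD(z^i,z^{i+1};\lambda_i,\lambda_{i+1})$. By Proposition \ref{prop:pair}, the bound on the excesses and \eqref{eq:sum}, there is a choice of the $z^i$ for which
\[
\sum_{i=0}^nd_i\le d+C\eps_s,\qquad\sum_{i=1}^{n-1}\big|\sfd(z^i_{t_i},z^{i+1}_{t_{i+1}})-\cD_i\big|\le C\eps_s.
\]
By Lemma \ref{le:lip}, $\sfd(x_t,z^1_{t_1})+\sfd(z^n_{t_n},y_{t'})\le C\eta$. Hence $\sfd(x_t,y_{t'})\le\sum_i\cD_i+C\eps_s$.

By Cauchy-Schwarz and the second expression in \eqref{eq:D}, whose last term telescopes,
\[
\Big(\sum_{i=0}^n\cD_i\Big)^2\le\sum_{i=0}^n\frac{\cD_i^2}{b_i}=\lambda\lambda'd\sum_{i=0}^n\frac{d_i^2}{\ell_i}+(\lambda'-\lambda)\big(\lambda'r^2(y_0)-\lambda r^2(x_0)\big).
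\]
Since $|d_i-\ell_i|\le C\rho_i$, we have
\[
\sum_i\frac{d_i^2}{\ell_i}=2\sum_id_i-d+\sum_i\frac{(d_i-\ell_i)^2}{\ell_i}\le d+C\eps_s.
\]
Thus $(\sum_i\cD_i)^2\le\cD^2+Cd\eps_s$, and \eqref{eq:upper} follows.
\end{proof}

For a good arc $\alpha$, let $\alpha[\tau]$ be its first point with $r=\tau$.

\begin{corollary}[Local cosine law]\label{cor:cos}
Let $\alpha,\alpha'$ be good arcs, $D:=\sfd(\alpha[1],\alpha'[1])$ and $\tau,\tau'\in[e^{-2h},e^{2h}]$. If one of the two numbers
\[
\sfd(\alpha[\tau],\alpha'[\tau']),\qquad\sqrt{(\tau-\tau')^2+\tau\tau'D^2}
\]
is at most $c$, then they differ by at most $C\eps_s$.
\end{corollary}
\begin{proof}
Parametrize the arcs as $(x_t),(y_t)$ with $x_0=\alpha[1]$ and $y_0=\alpha'[1]$. Let $x_t=\alpha[\tau]$, $y_{t+u}=\alpha'[\tau']$ and $L(v):=D+|v|$. By Lemma \ref{le:lip} and (G1), either assumption makes $L(u)$ small, and for $v$ between $0$ and $u$
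\[
cL(v)-C\eta\le\sfd(x_t,y_{t+v})\le C(L(v)+\eta).
\]
The second number in the statement is comparable to $L(u)$ up to $C\eta$ as well. So there is nothing to prove if $L(u)\le C\eps_s$.

Otherwise, pass from $(x_0,y_0)$ to $(x_t,y_t)$ by Proposition \ref{prop:chain}, and then move $v$ from $0$ to $u$. As long as $L(v)\le C\eps_s$ we have $a\le C\eps_s^2$. Afterwards we apply Proposition \ref{prop:chain} in steps during which $L$ grows by a fixed factor close to $1$. The errors form a geometric series, so $|a(x_t,y_{t+u})-D^2|\le C\eps_sL(u)$. This bounds the difference of the squares of the two numbers, and we divide by their sum.
\end{proof}

\subsection{The space of threads and the cone built over it}

We return to the original units. Let $s_k:=\theta_3e^{-kh}$ for $0\le k\le K$, where $K$ is the last index with $s_K\ge\omega$. At scale $\tau$ our errors now have size
\[
\zeta(\tau):=\tau\eps_\tau=\omega\tau^{1-\beta}.
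\]
For $\tau\in[s_K,s_0]$, $\zeta(\tau)$ is much smaller than $\tau$.

A \emph{thread} is a sequence $z=(\alpha_0,\dots,\alpha_K)$, with $\alpha_k$ a good arc at scale $s_k$, such that
\[
\sfd(\alpha_k[\tau],\alpha_{k+1}[\tau])\le C_1\zeta(s_k)\qquad\forall\tau\in[s_ke^{-2h},s_ke^{2h}].
\]
By \eqref{eq:dens}, Lemma \ref{le:lip}(i) and (G1), for a suitable $C_1$ every good arc at one of the scales $s_k$ can be extended, inwards and outwards, to a thread. For $\tau\in[s_K,s_0]$ we put $z[\tau]:=\alpha_k[\tau]$, where $k$ is the last index with $\tau\le s_k$. Using \eqref{eq:dens} again, for each $x\in\Omega$ with $r(x)\in[s_K,s_0]$ we can choose a thread $z_x$ with
\begin{equation}\label{eq:cover}
\sfd(x,z_x[r(x)])\le C\zeta(r(x)).
\end{equation}

Given threads $z,z'$, let $D_k:=\sfd(z[s_k],z'[s_k])/s_k$. By Corollary \ref{cor:cos}, $|D_{k+1}-D_k|\le C\omega s_k^{-\beta}$ whenever one of these two numbers is at most $c$. These errors form a geometric series with small sum. So if some $D_j$ is small then all of them are, and $|D_k-D_0|\le C\omega s_k^{-\beta}$. Put $\vartheta(z,z'):=2\arcsin(D_0/2)$ if $D_0\le1$, and $\vartheta(z,z'):=\pi$ otherwise. Another application of Corollary \ref{cor:cos} gives
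\begin{equation}\label{eq:law0}
\Big|\sfd(z[\tau],z'[\tau'])-\sqrt{\tau^2+\tau'^2-2\tau\tau'\cos\vartheta(z,z')}\Big|\le C\zeta(\tau)
\end{equation}
whenever one of the two terms is at most $c\tau$.

If $\vartheta(z,z')$ and $\vartheta(z',z'')$ are at most $c$, then
\begin{equation}\label{eq:tri}
\vartheta(z,z'')\le\vartheta(z,z')+\vartheta(z',z'')+C_2\omega.
\end{equation}
To see this, draw two adjacent planar sectors with these angles. The chord joining the points at radius $s_0$ on the outer rays meets the middle ray at some radius $\tau$. By \eqref{eq:law0}, applied to $z[s_0],z'[\tau]$ and to $z'[\tau],z''[s_0]$, the distance $\sfd(z[s_0],z''[s_0])$ exceeds the length of the chord by at most $C\omega$.

Fix $c_1$ much smaller than the constants $c$ in \eqref{eq:law0} and \eqref{eq:tri}. A \emph{chain} is a finite sequence of threads in which consecutive ones have $\vartheta\le c_1$. Its \emph{cost} is the sum of $\vartheta+C_2\omega$ over its steps. For $z\ne z'$, let $\sfd_\Z(z,z')$ be the minimum between $\pi$ and the infimum of the costs of chains from $z$ to $z'$. This is a distance on the set of threads, and we denote by $\sfd_\Y$ the distance of the cone over it.

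By \eqref{eq:tri}, a chain of cost at most $c_1$ can be merged into a single step without increasing its cost. Hence $\sfd_\Z=\vartheta+C_2\omega$ for distinct threads with $\min\{\sfd_\Z,\vartheta\}<c_1/2$, and \eqref{eq:law0} becomes
\begin{equation}\label{eq:law}
\big|\sfd(z[\tau],z'[\tau'])-\sfd_\Y((\tau,z),(\tau',z'))\big|\le C\zeta(\tau)\qquad\text{if one of the two terms is at most }c\tau.
\end{equation}

\begin{lemma}\label{le:geo}
If $l:=\sfd_\Z(z,z')<\pi$, there are threads $z^u$, $u\in[0,l]$, with $z^0=z$, $z^l=z'$ and $\sfd_\Z(z^u,z^{u'})\le|u-u'|+C\omega$.
\end{lemma}
\begin{proof}
Assume first that $\vartheta(z,z')\le c_1$. Take a geodesic from $z[s_1]$ to $z'[s_1]$ and two points $p,p'$ on it, in this order. Apply \eqref{eq:cover} and \eqref{eq:law0} to the three pieces, and draw the three corresponding planar triangles side by side around the origin. The resulting broken line has length at most $2s_1\sin(\vartheta(z,z')/2)+C\omega$, hence
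\[
\vartheta(z,z_p)+\vartheta(z_p,z_{p'})+\vartheta(z_{p'},z')\le\vartheta(z,z')+C\omega.
\]
Put $u(p):=\vartheta(z,z_p)$. By \eqref{eq:tri} we get $\vartheta(z_p,z_{p'})\le u(p')-u(p)+C\omega$. The function $u$ starts at most $C\omega$ away from $0$, ends at most $C\omega$ away from $\vartheta(z,z')$, and changes by at most $C\omega$ between points at distance at most $\omega$. So its range is $C\omega$-dense in $[0,\vartheta(z,z')]$, and we can take the $z^u$ among the $z_p$.

In general, take a chain of cost at most $l+\omega$ and parametrize each step as above, on an interval of length equal to its cost. Between two parameters there are at most two incomplete steps, and complete steps produce no error. Finally restrict to $[0,l]$ and redefine $z^l:=z'$.
\end{proof}

\subsection{Global metric properties, the measure, and conclusion}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\textbf{Distances.} Consider a geodesic in $\Omega\cap\{s_K\le r\le s_0\}$. By \eqref{eq:rough}, it spends length at most $C\tau$ in $\{r\le\tau\}$. So it can be cut into pieces of length at most $c\tau_i$, where $\tau_i$ is the value of $r$ at the start of the piece, with boundedly many $\tau_i$ in each dyadic range. As $\beta<1$, we have $\sum_i\zeta(\tau_i)\le C\omega$. The same is true for a segment in the planar annulus of radii $s_K,s_0$.

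We claim that for all threads and all $\tau,\tau'\in[s_K,s_0]$
\begin{equation}\label{eq:up}
\sfd(z[\tau],z'[\tau'])\le\sfd_\Y((\tau,z),(\tau',z'))+C\omega.
\end{equation}
The cone distance is the length of the planar segment between the points with polar coordinates $(\tau,0)$ and $(\tau',\sfd_\Z(z,z'))$. If the segment avoids the open disc of radius $s_K$, cut it as above at points $(\tau_i,u_i)$. Then apply \eqref{eq:law} to consecutive points $z^{u_i}[\tau_i]$, with $z^u$ given by Lemma \ref{le:geo}, and sum. Taking $z=z'$ and using $\sfd(z[s_K],\O)\le2s_K\le C\omega$, we obtain in particular
\begin{equation}\label{eq:tip}
\sfd(z[\tau],\O)\le\tau+C\omega.
\end{equation}
If the segment meets the disc, its length is at least $\tau+\tau'-2s_K$, and \eqref{eq:up} follows from \eqref{eq:tip}.

By \eqref{eq:cover}, \eqref{eq:tip} and Proposition \ref{prop:w}, $|r-\sfd_\O|\le C\omega$ on $\Omega\cap\{r\le s_0\}$. On this set define $\mad'(x):=(r(x),z_x)$, where $z_x$ is arbitrary if $r(x)<s_K$. From \eqref{eq:cover} and \eqref{eq:up} we get
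\[
\sfd(x,y)\le\sfd_\Y(\mad'(x),\mad'(y))+C\omega.
\]
Conversely, let $x,y$ be joined by a geodesic in $\Omega\cap\{r\le s_0\}$. If it meets $\{r<s_K\}$, its length is at least $r(x)+r(y)-2s_K$. If not, cut it as above and use \eqref{eq:cover}, \eqref{eq:law} and the triangle inequality in the cone. In both cases
\[
\sfd_\Y(\mad'(x),\mad'(y))\le\sfd(x,y)+C\omega.
\]

Now partition $B_{\theta_2}$ into finitely many Borel sets of diameter at most $\omega$. Pick a point $\bar x$ in each set and let $\pr:=z_{\bar x}$ on it. Let $\Z$ be the finite set of these threads and $\mad:=(\sfd_\O,\pr)$. By the last inequality $\sfd_\Y(\mad,\mad')\le C\omega$ on $B_{\theta_2}$, which proves (1). Moreover, by \eqref{eq:cover} and \eqref{eq:law},
\begin{equation}\label{eq:near}
x\in B_{\theta_2},\quad\sfd(x,z[\tau])\le C\zeta(\tau)\qquad\Longrightarrow\qquad\sfd_\Y(\mad(x),(\tau,z))\le C\omega.
\end{equation}
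Taking $x=z[\tau]$ with $s_K\le\tau\le\theta-C\omega$ gives (2).

\textbf{The measure.} Let ${\sf D}_t(\tau,z):=(e^{-t}\tau,z)$, and fix $t\in[0,h]$ and $U:=B_{\theta_{3/2}}$. Let $x\in U$ with $r(x)\in(s_{k+1},s_k]$ and $k\le K-2$. If $x$ is good at scale $s_k$, extend its arc to a thread and apply \eqref{eq:near} to $x$ and $x_t$. This gives $\sfd_\Y(\mad(x_t),{\sf D}_t\mad(x))\le C\omega$. The other points of this shell have measure at most $C\delta s_k^{-2}$ by Proposition \ref{prop:good}, and for them this distance is at most $Cs_k$. Where $r\le s_{K-1}$ it is at most $C\omega$. Hence
\begin{equation}\label{eq:equiv}
\int_U\sfd_\Y(\mad(x_t),{\sf D}_t\mad(x))\,\d\mm(x)\le C\omega+C\sum_{k\le K}\frac\delta{s_k}\le C\omega.
\end{equation}

Let $\mu:=\mad_*(\mm|_{B_{\theta_2}})$ and $T_t\Phi:=e^{-Nt}\Phi\circ{\sf D}_t$. Suppose that $\Phi$ is $C$-Lipschitz and vanishes outside $B_\theta(\O_\Y)$. By \eqref{eq:rad}, only points of $U$ reach $B_\theta$ within time $h$, and $\Delta w=N$ on $U$. So \eqref{eq:jac} gives $\int_U\Phi(\mad(x_t))\,\d\mm=e^{Nt}\int\Phi\,\d\mu$, and by \eqref{eq:equiv}
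\begin{equation}\label{eq:inv}
\Big|\int(\Phi-T_t\Phi)\,\d\mu\Big|\le C\omega\qquad\forall t\in[0,h].
\end{equation}
Fix a Lipschitz function $\phi\ge0$ supported in $[\theta/2,\theta]$ with $\int\phi(\tau)\tau^{N-1}\d\tau=1$, and define $\mm_\Z:=\pr_*(\phi(\sfd_\O)\mm)$. Given $f$ as in (3), put
\[
\Phi(\tau,z):=f(\tau,z)-\phi(\tau)\int_0^\theta f(u,z)u^{N-1}\d u,\qquad\Psi(\tau,z):=\int_0^1\Phi(u\tau,z)u^{N-1}\d u.
\]
Both functions are $C$-Lipschitz and vanish outside $B_\theta(\O_\Y)$, and $\int\Phi\,\d\mu=\int f\,\d\mu-\int f\,\d\mm_\Y$. Since $\tau\partial_\tau\Psi+N\Psi=\Phi$, we have $\int_0^hT_t\Phi\,\d t=\Psi-T_h\Psi$. Applying \eqref{eq:inv} to $\Phi$ and to $\Psi$ we get $h|\int\Phi\,\d\mu|\le C\omega$, which is (3).

The last assertion follows from (1) and (2), because geodesics with endpoints in $B_{\theta/2}$ stay in $B_\theta$.
\end{proof}

\section{Optimality}

Here we prove Theorem \ref{thm:sharp}. Let $S_t$ be the sphere of radius $t$ around $\O$ in a geodesic space. Suppose that $B_\theta(\O)$ is at pointed Gromov-Hausdorff distance $\zeta$ from the ball of a cone, and fix $t<\theta$. Points can be moved radially in the cone, and towards $\O$ in $\X$. So, for small $\zeta$, $\diam S_t$ is within $C\zeta$ of the diameter of the sphere of radius $t$ in the cone, which is linear in $t$. Therefore, for fixed $t,t'\in(0,\theta)$,
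\begin{equation}\label{eq:obs}
\Big|\frac{\diam S_t}t-\frac{\diam S_{t'}}{t'}\Big|\le C\zeta.
\end{equation}
It is thus enough to find, for all small $\eps$, spaces in which the left hand side is at least $c\eps$ and \eqref{eq:hyp} holds with $\delta\le C\eps^{N-1}$, respectively $\delta\le C\eps^{(N+2)/2}$.

\paragraph{Cutting an edge: the exponent $\frac1{N-1}$.} Let $a:=\theta/4$. For $x=(x_1,x_2,x')\in\R^n$, $n\ge2$, consider the convex body
\[
\mathcal K:=\big\{x:\ x_1-|x_2|\ge\max\{20|x'|,\ \eps(x_1-a)\},\ |x|\le2\big\},
\]
with $\O$ the origin. For real $N>2$, let $\X$ be $\mathcal K$ with $n=2$ and the measure $(x_1-|x_2|)^{N-2}\d x$. It is $\RCD(0,N)$, because the density is the power $N-2$ of a concave function. For integer $N$, let $\X$ be the double of $\mathcal K$ with $n=N$. In both cases the part of the unit ball which is removed in passing from $0$ to $\eps$ has measure at most $C\eps^{N-1}$. So \eqref{eq:hyp} holds with $\delta\le C\eps^{N-1}$.

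For $p\in S_t$, $t<1$, let $u_p:=(p_1-|p_2|)/t$. The tangent of the angle between $p$ and the first axis is at most $1-u_p/2$, so this angle is at most $\pi/4-u_p/4$. Hence $|p-p'|\le t(\sqrt2-(u_p+u_{p'})/6)$ for $p,p'\in S_t$. In the double, changing sheet costs at most $2\,{\rm dist}(p,\partial\mathcal K)\le tu_p/10$. In all cases
\[
\sfd(p,p')\le t\big(\sqrt2-(u_p+u_{p'})/15\big).
\]
On $S_{3a}$ we have $p_1>2a$ and thus $u_p\ge\eps/3$, while $S_a$ contains the points $(a,\pm a,0)/\sqrt2$. So the left hand side of \eqref{eq:obs} is at least $c\eps$.

The double of $\mathcal K$ is a Gromov-Hausdorff limit of smooth convex hypersurfaces of $\R^{N+1}$, and volumes of balls converge \cite{Co97}. This gives the smooth examples.

\paragraph{Stretching a thin tube: the exponent $\frac2{N+2}$.} Let $p:=N-3>0$. On the set $\X^\circ$ of $(r,y,\varphi)\in(0,2)\times(0,\frac\pi2)^2$ consider
\begin{gather*}
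g=\d r^2+f_1^2\d y^2+f_2^2\d\varphi^2,\qquad\mm=f_3^p\,{\rm vol}_g,\\
f_1=\tfrac r2e^{u_1},\qquad f_2=\tfrac r2\cos y\,e^{u_2},\qquad f_3=r\sin y\,e^{u_3}.
\end{gather*}
For $u_j=0$ this is a weighted cone over an octant of the sphere of radius $\frac12$. Let $A,B:[0,\infty)\to[0,1]$ be smooth, with $A=1$ on $[0,1]$, $A=0$ on $[2,\infty)$, $B=1$ on $[0,2]$ and $B=0$ on $[3,\infty)$. We evaluate them at $y/\sqrt\eps$. For a small $\lambda>0$, fixed independently of $\eps$, and $\eps\ll\lambda$, put
\[
u_1:=-\lambda\eps rA,\qquad u_3:=u_1+\tfrac1p\tan y\,\partial_yu_1,\qquad U:=-\eps^2rB^2,\qquad u_2:=U-u_1-pu_3.
\]
Then $\mm=\frac14r^{N-1}\sin^py\cos y\,e^U\d r\,\d y\,\d\varphi$. Since $r$ is the distance from the tip, \eqref{eq:hyp} holds with $\delta\le C\eps^2\eps^{(p+1)/2}=C\eps^{(N+2)/2}$.

We check that $\Ric_N:=\Ric-p\Hess f_3/f_3$ is non-negative. Let $e_y,e_\varphi$ be the unit coordinate vectors. The mixed terms involving $e_\varphi$ vanish. The $u_j$ do not depend on $y$ for $y\le\sqrt\eps$ and vanish for $y\ge3\sqrt\eps$. Moreover
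\[
\partial_ru_j=u_j/r=O\big((\lambda\eps+\eps^2)B^2\big),\qquad\partial_yu_j=O(\lambda\sqrt\eps),\qquad\partial_y^2u_j=O(\lambda).
\]
In particular $\cot y\,\partial_yu_j=O(\lambda)$. The warped product formulas thus show that $\Ric_N(e_y,e_y)$ and $\Ric_N(e_\varphi,e_\varphi)$ differ from their unperturbed value $3(1+p)/r^2$ by $O(\lambda)/r^2$. So both are at least $1/r^2$. Next,
\[
\Ric_N(\partial_r,\partial_r)=-r^{-2}\partial_r(r^2\partial_rU)-(\partial_ru_1)^2-(\partial_ru_2)^2-p(\partial_ru_3)^2\ge\eps^2B^2/r,
\]
and
\begin{align*}
-\Ric_N(\partial_r,\partial_y)={}&\partial_r\partial_y(u_2+pu_3)+\partial_r(u_2-u_1)\,(\partial_yu_2-\tan y)\\
&+p\,\partial_r(u_3-u_1)\,(\partial_yu_3+\cot y).
\end{align*}
By the choice of $u_3$ and $u_2$ we have $\partial_y(u_2+pu_3)+p(u_3-u_1)\cot y=\partial_yU$. So the terms of order $\sqrt\eps$ cancel, and $|\Ric_N(\partial_r,e_y)|\le C\eps^{3/2}B/r$. The square of this is at most $(\eps^2B^2/r)\cdot r^{-2}$, hence $\Ric_N\ge0$.

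Let $\X$ be the completion of $\X^\circ$ and $\O$ its tip. By reflections, $g$ extends to a smooth metric on $(0,2]\times\mathbb S^2$, so the lateral faces are totally geodesic. The face $r=2$ is convex. Geodesics avoid the tip, since the cross sections have angular diameter close to $\pi/4$. Thus $\X^\circ$ is a geodesically convex weighted Riemannian manifold of full measure in $\X$ with $\Ric_N\ge0$. It follows that $\X$ is ${\sf CD}(0,N)$ \cite{LV,St} and infinitesimally Hilbertian.

Put $D:=2\sin(\pi/8)$, the value of $\diam S_t/t$ in the unperturbed cone. We claim that for $t\le1$
\begin{equation}\label{eq:diam}
D+c\lambda\eps t\le\frac{\diam S_t}t\le D+C\lambda\eps t.
\end{equation}
The upper bound holds because $|u_j|\le C\lambda\eps t$ on $\{r\le t\}$. For the lower bound, take a geodesic from $(t,0,0)$ to $(t,0,\frac\pi2)$; along it $r\ge t/2$.

If it stays in $\{y\le\sqrt\eps\}$, then along it $u_1\ge-2\lambda\eps$ and $u_2\ge u:=\lambda\eps t/2$. The metric $\frac14(e^{-4\lambda\eps}\d y^2+e^{2u}\cos^2y\,\d\varphi^2)$ is that of a sector of a round sphere, in which the arc $y=0$ is minimizing and has length $e^u\pi/4$. So the geodesic has length at least $2t\sin(e^u\pi/8)$.

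If it reaches $y=\sqrt\eps$, then its projection to the unperturbed octant has length at least $\pi/4+c\eps$. Indeed, $\arccos(\cos y\cos\varphi)+\arccos(\cos y\sin\varphi)\ge\frac\pi2+cy^2$. So its length is at least $(1-C\lambda\eps)(D+c\eps)t$, which is enough for small $\lambda$.

This proves \eqref{eq:diam}. Choosing $t=\theta/2$ and $t'$ a small fixed multiple of $t$, the left hand side of \eqref{eq:obs} is at least $c\lambda\eps$. The proof of Theorem \ref{thm:sharp} is complete.\qed

\end{document}
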